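# Singular accessibility classes of partially hyperbolic diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract**

We construct a $C^\infty$ volume-preserving partially hyperbolic diffeomorphism with an accessibility class that is not an immersed $C^1$ submanifold. This answers a question in Wilkinson's ICM address. The center has dimension two, the smallest possible. Dissipative variants show that the center bunching condition of Rodriguez Hertz and Vásquez is sharp. We also disprove, for every integer $r\geq1$, Wilkinson's conjecture that the accessibility classes of a $C^r$, $r$-bunched diffeomorphism are $C^r$ submanifolds.

## Contents

- Introduction
- 1 Background on fibered diffeomorphisms and their holonomies
- 2 Recognizing an accessibility class
- 3 An invariant torus with a singular point
- 4 Singular classes of smooth diffeomorphisms
- 5 Loss of regularity under bunching
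- A On the model vector field

# Introduction

A partially hyperbolic diffeomorphism carries two invariant foliations, the strong stable and the strong unstable one. Travelling along their leaves partitions the manifold into *accessibility classes*. If the foliations were smooth, the orbit theorem of Stefan and Sussmann would make each class an immersed submanifold. In general they are only Hölder continuous, and that theorem does not apply.

## Subject of the paper

This paper is about the regularity of accessibility classes. We use the terminology of [14].

**Definition.** A diffeomorphism $f$ of a closed manifold $M$ is **partially hyperbolic** if there are an invariant splitting $TM=E^s\oplus E^c\oplus E^u$, a Riemannian metric, and continuous positive functions with $\nu,\hat\nu<1$ and $\nu<\gamma<\hat\gamma^{-1}<\hat\nu^{-1}$, such that unit vectors in the three bundles satisfy
$$\|Df\,v^s\|<\nu,\qquad \gamma<\|Df\,v^c\|<\hat\gamma^{-1},\qquad \hat\nu^{-1}<\|Df\,v^u\|.$$
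It is **$q$-bunched** if the functions can be chosen so that
$$\nu<\gamma^q,\qquad \hat\nu<\hat\gamma^q,\qquad \nu<\gamma\hat\gamma^q,\qquad \hat\nu<\hat\gamma\gamma^q .$$
For $q=1$ this amounts to $\max\{\nu,\hat\nu\}<\gamma\hat\gamma$, and $f$ is called **center bunched**.

The bundles $E^s,E^u$ are tangent to invariant foliations $W^s,W^u$ [6]. The **accessibility class** of a point consists of the points joined to it by finitely many paths, each contained in a leaf of $W^s$ or $W^u$. One calls $f$ **dynamically coherent** if $E^s\oplus E^c$ and $E^c\oplus E^u$ are tangent to invariant foliations.

Two cases are well understood.

- If $\dim E^c=1$, all accessibility classes are immersed $C^1$ submanifolds; see [5], [9] and [15, §3].
- If $\dim E^c=2$ and $f$ is dynamically coherent, Rodriguez Hertz and Vásquez [11] showed that the classes are immersed topological manifolds. They are of class $C^1$ if moreover $f$ is $C^2$ and center bunched.

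## Results

Wilkinson [15, §3] raised the following question, and described it as an important obstacle to the Pugh–Shub accessibility conjecture.

*I) Are accessibility classes always immersed $C^1$ submanifolds when $\dim E^c>1$?*

The answer is negative (Thm. 4.1).

**Theorem A.** There is a $C^\infty$, volume-preserving, dynamically coherent partially hyperbolic diffeomorphism of $\mathbb T^5$, with $\dim E^c=2$, having a compact accessibility class which is not an immersed $C^1$ submanifold.

Products with the identity map of a torus give examples in every center dimension $\geq2$.

The singularity is modelled on the surface parametrized by
$$(x,t)\mapsto (x,\,t^3,\,xt).$$
This surface is singular only at the origin, and yet it is foliated by the straight lines $t=\mathrm{const}$. Sliding along them from $x=0$ to $x\neq0$ sends $(t^3,0)$ to $(t^3,xt)$, a map which is only Hölder continuous. So a foliation with smooth leaves can carry a singular point to a regular one. The surface is also invariant under the diagonal flow with rates $-1,\ 3w,\ w-1$, in which the $x$-direction is the most contracted as soon as $w>0$. We insert this model in a torus, and then perturb so that the resulting singular hypersurface becomes a single class.

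The two center rates of the model differ by $1+2w$, while center bunching asks for a difference smaller than $1$. This bears on a second question.

*II) Can the center bunching hypothesis in [11] be relaxed?*

**Theorem B.** For every $\theta>1$ there is a $C^\infty$, dynamically coherent partially hyperbolic diffeomorphism of $\mathbb T^5$, with $\dim E^c=2$ and
$$\max\{\nu,\hat\nu\}^{\theta}<\gamma\hat\gamma,$$
having a compact accessibility class which is not an immersed $C^1$ submanifold.

Finally, Wilkinson [14, Conjecture 1.3] conjectured a positive answer to the following.

*III) If $f$ is $C^r$ and $r$-bunched, is every accessibility class an injectively immersed $C^r$ submanifold?*

A different construction shows that the answer is again negative, even with stronger bunching (§5).

**Theorem C.** Let $1\leq r\leq q$ be integers. There is a $C^r$, volume-preserving, dynamically coherent, $q$-bunched partially hyperbolic diffeomorphism of $\mathbb T^4$ having a compact accessibility class which is not an immersed $C^r$ submanifold. If $q=r\geq2$, the class is not even of class $C^{r-1/3}$.

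**Remark.** The classes we exhibit are topological tori. We do not decide whether accessibility classes are always topological manifolds, which is part of [8, Problem 16]. Theorem C concerns the conjecture as stated in [14] and [11]. It does not exclude versions in which $f$ has more derivatives than are claimed for its classes, nor the case $r=\infty$.

**Structure of the paper:** In §1 we describe a class of toral diffeomorphisms whose holonomies are given by an explicit limit. §2 gives a criterion for an invariant set to be a single accessibility class. The singular torus is built in §3, using a vector field constructed in Appendix A. Theorems A and B are proven in §4, and Theorem C in §5.

**Relation to the literature:** The closest work is [11], whose methods go back to F. Rodriguez Hertz [10]. Regularity of the classes for two-dimensional center is used in [7] and [2]. In §2 we adapt Brin's quadrilateral argument [3], which is standard for skew products [4]. The approximation by conjugations in §5 is in the spirit of Anosov and Katok [1].

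**Conventions and notation:** Manifolds are second countable, and "smooth" means $C^\infty$. For non-integer $s$, $C^s$ denotes the Hölder class. We fix a smooth function $\rho\colon\mathbb R\to[0,1]$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Center coordinates are always called $(z,y)$. For a function $H$, possibly depending on further variables, we put
$$X_H=H_y\,\partial_z-H_z\,\partial_y .$$
This vector field is divergence free.

# 1 Background on fibered diffeomorphisms and their holonomies

All our examples preserve a linear foliation of a torus and act linearly in the transverse directions. In this section we specialize the standard theory [6] to such maps.

## 1.1 Fibered diffeomorphisms

Fix an orthogonal splitting $\mathbb R^d=F^s\oplus F^u\oplus C$. Put $F=F^s\oplus F^u$, and let $\pi\colon\mathbb R^d\to F$ be the projection. Let $M$ be the quotient of $\mathbb R^d$ by a lattice.

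**Definition 1.1.** A $C^1$ diffeomorphism $f$ of $M$ is **fibered**, with constants $\mu,\hat\mu<1$, if:

a) It has a lift $\tilde f$ with $\pi\circ\tilde f=L\circ\pi$, where $L\in GL(F)$ preserves $F^s$ and $F^u$, with $\|L|_{F^s}\|\leq\mu$ and $\|L^{-1}|_{F^u}\|\leq\hat\mu$.

b) The restriction $D^cf:=Df|_C$ satisfies $\mu\|(D^cf)^{-1}\|<1$ and $\hat\mu\|D^cf\|<1$ everywhere.

**Lemma 1.2.** A fibered diffeomorphism is partially hyperbolic and dynamically coherent, with $E^c=C$. One may take any continuous functions with $\nu,\hat\nu<1$ and
$$\mu<\nu<\gamma<\|(D^cf)^{-1}\|^{-1},\qquad \hat\mu<\hat\nu<\hat\gamma<\|D^cf\|^{-1}.$$

*Proof.* On $F^s\oplus C$ write $D_pf(v,c)=(Lv,\,N_pv+D^c_pf\,c)$. The graphs of linear maps $\sigma_p\colon F^s\to C$ form an invariant bundle iff
$$\sigma_p=(D^c_pf)^{-1}(\sigma_{f(p)}L-N_p).$$
By b), the right-hand side is a contraction on the space of continuous $\sigma$. Its fixed point defines $E^s$. The same argument for $f^{-1}$ defines $E^u$.

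Declare $E^s,C,E^u$ orthogonal, keep the Euclidean norm on $C$, and make $\pi$ isometric on $E^s$ and $E^u$. The required inequalities hold for this continuous metric. Being strict, they also hold for a smooth approximation. Finally, $E^s\oplus E^c=F^s\oplus C$ and $E^u\oplus E^c=F^u\oplus C$ are tangent to invariant linear foliations. □

## 1.2 Holonomies

A lifted leaf $\widetilde W^s(p)$ is complete and tangent to the graphs of the uniformly bounded maps $\sigma$. Hence $\pi\colon\widetilde W^s(p)\to\pi(p)+F^s$ is a covering, and so a diffeomorphism.

For $\delta\in F^s$, let $h_\delta(p)$ be the point of $\widetilde W^s(p)$ lying over $\pi(p)+\delta$. Then
$$h_\delta^{-1}=h_{-\delta},\qquad \tilde f\circ h_\delta=h_{L\delta}\circ\tilde f,\qquad |h_\delta(p)-p|\leq K|\delta|,$$
where $K=1+\sup\|\sigma\|$. We define $h_\delta$ for $\delta\in F^u$ in the same way. These maps descend to $M$, and we call them **holonomies**. The accessibility classes are the orbits of the group they generate.

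The next lemma has an unstable counterpart, obtained by replacing $f$ with $f^{-1}$.

**Lemma 1.3.** Put $\xi=\mu\sup\|(D^cf)^{-1}\|<1$. Let $p\in\mathbb R^d$ and $\delta\in F^s$. Suppose that points $q_n$ satisfy
$$\pi(q_n)=\pi(\tilde f^np)+L^n\delta,\qquad |q_n-\tilde f^np|\leq K'\mu^n|\delta|.$$
Then $|\tilde f^{-n}q_n-h_\delta(p)|\leq(K+K')\,\xi^n|\delta|$.

*Proof.* The points $q_n$ and $\tilde f^n(h_\delta p)=h_{L^n\delta}(\tilde f^np)$ lie in the same translate of $C$, at distance at most $(K+K')\mu^n|\delta|$. The map $\tilde f^{-1}$ sends translates of $C$ to translates of $C$, with Lipschitz constant $\xi/\mu$ on each of them. □

**Corollary 1.4.** Let $f$ be fibered.

a) Denote by $T_\delta$ the translation by $\delta$. Then
$$h_\delta=\lim_{n\to\infty} f^{-n}\,T_{L^n\delta}\,f^n\quad(\delta\in F^s),\qquad h_\delta=\lim_{n\to\infty} f^{n}\,T_{L^{-n}\delta}\,f^{-n}\quad(\delta\in F^u).$$
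The point $h_\delta(p)$ depends continuously on $(\delta,p)$. For fixed $L$, the map $h_\delta$ depends $C^0$-continuously on $f$ in the $C^1$ topology.

b) Let $\Psi$ be a $C^1$ diffeomorphism with a lift satisfying $\pi\circ\tilde\Psi=\pi$. If $\Psi f\Psi^{-1}$ is fibered, its holonomies are $\Psi h_\delta\Psi^{-1}$.

c) Let $\Sigma=f(\Sigma)$ be compact, with preimage $\tilde\Sigma\subset\mathbb R^d$. Suppose there is $K'$ such that, for all $p\in\tilde\Sigma$ and $\delta\in F$, some $p'\in\tilde\Sigma$ satisfies $\pi(p')=\pi(p)+\delta$ and $|p'-p|\leq K'|\delta|$. Then all holonomies preserve $\Sigma$.

*Proof.* Apply Lemma 1.3. For a) take $q_n=\tilde f^np+L^n\delta$, and note that the error bound is uniform for $C^1$-nearby maps. For b) apply the lemma to $\Psi f\Psi^{-1}$ at $\tilde\Psi(p)$, with $q_n=\tilde\Psi(\tilde f^nh_\delta p)$. For c) take $q_n\in\tilde\Sigma$, and use that $\tilde\Sigma$ is closed and invariant. □

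## 1.3 Immersed and embedded submanifolds

The following observation lets us test regularity locally.

**Lemma 1.5.** Let $\Sigma\subset M$ be a topological $n$-manifold, some nonempty open subset of which is a smooth submanifold. If $\Sigma$ is the image of a $C^s$ immersion $\iota\colon N\to M$ with $s\geq1$, then $\Sigma$ is an embedded $C^s$ submanifold.

*Proof.* The image of $\iota$ covers the smooth part of $\Sigma$, so $\dim N\geq n$. As $\iota$ is locally injective, invariance of domain gives $\dim N=n$ and shows that $\iota\colon N\to\Sigma$ is open. So near each of its points, $\Sigma$ agrees with the image of an open set on which $\iota$ is an embedding. □

# 2 Recognizing an accessibility class

We show that a holonomy-invariant manifold with one center dimension is a single class, provided some quadrilaterals fail to close up (Prop. 2.1). We then explain how to prescribe this failure in a skew product (Lemma 2.2).

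For $\delta\in F^s$ and $\delta'\in F^u$ put
$$[\delta,\delta']=h_{-\delta}\circ h_{-\delta'}\circ h_{\delta}\circ h_{\delta'} .$$

**Proposition 2.1.** Let $f$ be fibered. Let $\Sigma\subset M$ be a connected topological manifold of dimension $\dim F+1$, preserved by all holonomies. Suppose that every accessibility class contained in $\Sigma$ has a point which is not fixed by $[\delta,\delta']$. Then $\Sigma$ is a single accessibility class.

*Proof.* Fix a class in $\Sigma$, and let $p\in\tilde\Sigma$ be a lift of such a point. The path $s\mapsto[s\delta,s\delta'](p)$, $s\in[0,1]$, is nonconstant. It lies in $p+C$ and projects into the class. Its image contains an open arc $J$. The continuous map
$$F^s\times F^u\times J\to\tilde\Sigma,\qquad(\alpha,\beta,p')\mapsto h_\beta h_\alpha(p')$$
is injective, because $\alpha$ and $\beta$ are recovered by applying $\pi$. By invariance of domain its image is open.

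So the class has an interior point in $\Sigma$. The holonomies generate a group of homeomorphisms of $\Sigma$ which is transitive on the class, hence the class is open in $\Sigma$. This holds for every class, and $\Sigma$ is connected. □

Now let $B$ be a positive power of $\begin{pmatrix}2&1\\1&1\end{pmatrix}$, acting on $\mathbb T^2=\mathbb R^2/\mathbb Z^2$, with eigenvalues $\lambda>1$ and $\lambda^{-1}$. Write $(1,0)=\delta+\delta'$, with $\delta$ on the stable and $\delta'$ on the unstable eigenline. Let $b_0\in\mathbb T^2$ be the class of $\delta'$, and put
$$\Omega=\{0\}\cup\{\pm B^jb_0: j\in\mathbb Z\}.$$
The unstable eigenline contains no nonzero integer vector, so the listed points are pairwise distinct. Since $b_0$ is homoclinic to $0$, the set $\Omega$ is compact and $b_0$ is isolated in it.

Consider a fibered diffeomorphism of a product of tori $\mathbb T^2\times P$, of the form
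$$f(b,p)=(Bb,\,G_b(p)),$$
where the first factor $\mathbb R^2$ is contained in $F$ and $L|_{\mathbb R^2}=B$. Holonomies along the eigenlines of $B$ translate the coordinate $b$ arbitrarily. Hence *every accessibility class meets the fiber $b=0$*.

**Lemma 2.2.** Suppose that $G_b=G$ for $b\in\Omega\setminus\{b_0\}$, and $G_{b_0}=G\circ\psi$. Then $[\delta,\delta'](0,p)=(0,\psi(p))$ for all $p\in P$.

*Proof.* The four holonomies move the base point along $0\to b_0\to0\to-b_0\to0$. We compute them with Cor. 1.4 a). The first involves only the fiber maps over $0$ and over $B^{-j}b_0$ with $j\geq1$. The last two involve only those over $0$ and over the orbit of $-b_0$. All of these equal $G$, so these three holonomies act as the identity on $P$. The second acts as $\lim G^{-n}\circ(G^n\circ\psi)=\psi$. □

# 3 An invariant torus with a singular point

In this section we construct a diffeomorphism of a $3$-torus preserving a singular $2$-torus (Prop. 3.4). We fix a parameter $w\in(0,\frac12]$.

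## 3.1 The model

Let $X=\mathbb R^2\times\mathbb R/\mathbb Z$, with coordinates $(x,z,y)$ and origin $o$. Choose two odd smooth functions:

- $\zeta$, equal to $t^3$ near $0$ and to $t$ for $|t|\geq1$, with $\zeta'(t)>0$ for $t\neq0$;
- $\eta$, compactly supported and equal to $t$ near $0$, with
$$\int_0^\infty\eta\,dt=\int_0^\infty\eta\,\zeta'\,dt=0.\tag{3.1}$$

Since $1$ and $\zeta'$ are linearly independent on $(0,\infty)$, condition (3.1) can be achieved by a correction supported away from $0$. Define $\Phi\colon\mathbb R^2\to X$ by $\Phi(x,t)=(x,Z,Y)$, where
$$Z=(1-\rho(x))\,t+\rho(x)\,\zeta(t),\qquad Y=x\,\rho(x)\,\eta(t).$$
Then $\Phi(x,t)=(x,t^3,xt)$ near the origin, and $\Phi(x,t)=(x,t,0)$ outside a compact set.

**Lemma 3.1.** The image $S_0=\Phi(\mathbb R^2)$ is the graph of a continuous map $u\colon\mathbb R^2\to\mathbb R/\mathbb Z$. Away from the origin $\Phi$ is an embedding, so $S_0\setminus\{o\}$ is a closed smooth submanifold of $X\setminus\{o\}$.

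*Proof.* The function $Z$ is strictly increasing in $t$, so $(x,t)\mapsto(x,Z)$ is a homeomorphism of $\mathbb R^2$. The derivative $Z_t$ vanishes only where $t=0$ and $\rho(x)=1$. There $Y_t=x$. □

The next proposition is proven in Appendix A.

**Proposition 3.2.** There is a smooth vector field $V$ on $X$ such that:

a) $dx(V)=-x$, and $V$ equals $V_0:=-x\partial_x+z\partial_z$ outside a compact set.

b) The flow of $V$ preserves $S_0$, and $V(o)=0$.

c) On $\{x=0\}$ we have $dz(V)=z\cdot e(z,y)$ with $e>0$.

d) At every zero of $V$, the linearization of $V|_{\{x=0\}}$ has two real eigenvalues. They are at least $w-1$, and they differ by at most $1+2w$.

e) If $w=\frac12$, then $V$ is divergence free.

## 3.2 Growth along the center

Let $\lambda_0=(3+\sqrt5)/2$, and let $\varphi$ be the flow of $V$ at time $\log\lambda_0$. Outside a compact set, $\varphi$ equals
$$A(x,z,y)=(\lambda_0^{-1}x,\ \lambda_0z,\ y).$$
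We write $D^c$ for derivatives along $C=\operatorname{span}(\partial_z,\partial_y)$.

We use the semi-uniform subadditive ergodic theorem [12], [13]. Let $(a_n)$ be a subadditive sequence of continuous functions over a continuous map of a compact metric space. Suppose that $\lim\frac1n\int a_n\,dm\leq a$ for every ergodic probability measure $m$. Then, for every $a'>a$ and all large $n$, one has $a_n<na'$ everywhere.

**Lemma 3.3.** For every $\varepsilon>0$ there is $n\geq1$ such that, with $\mu=\lambda_0^{-n}$, all the matrices $T=D^c_p\varphi^n$, $p\in X$, satisfy
$$\|T^{-1}\|<\mu^{-(1-w+\varepsilon)},\qquad \|T\|\,\|T^{-1}\|<\mu^{-(1+2w+\varepsilon)}.\tag{3.2}$$

*Proof.* Both $\varphi$ and $D^c\varphi$ extend continuously to the one-point compactification of $X$, with $D^c_\infty\varphi=\operatorname{diag}(\lambda_0,1)$.

A recurrent point of $X$ has $x=0$ by Prop. 3.2 a), and then $z=0$ by c). On the circle $x=z=0$ the field $V$ has a zero, so the recurrent points there are the zeros of $V$. By Poincaré recurrence, every ergodic measure is therefore a Dirac mass at $\infty$ or at a zero of $V$.

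The logarithms of the two quantities in (3.2) are subadditive in $n$. At the above fixed points their growth rates are at most $(1-w)\log\lambda_0$ and $(1+2w)\log\lambda_0$ respectively. This is clear at $\infty$, and follows from d) at the zeros of $V$. The theorem quoted above concludes the proof. □

## 3.3 Passing to a torus

**Proposition 3.4.** Let $\varepsilon>0$, and let $n,\mu$ be as in Lemma 3.3. There are a torus $P=(\mathbb R^2/\Lambda)\times\mathbb R/\mathbb Z$, a smooth diffeomorphism $G$ of $P$, and a topological $2$-torus $S=G(S)$, with the following properties.

a) A lift of $G$ satisfies $x\circ\tilde G=\mu x$, and all the matrices $D^c_pG$ satisfy (3.2). If $w=\frac12$, then $G$ preserves volume.

b) $S$ is the image of a smooth injective map $\mathbb R^2/\Lambda\to P$, with a lift which preserves the coordinate $x$.

c) There is an embedded closed disc $D\subset\mathbb R^2/\Lambda$ around $0$ such that $S$ agrees with $S_0$ over $D$, and with $\{y=0\}$ elsewhere.

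*Proof.* Put $\Theta=A^{-1}\circ\varphi$. Choose a closed disc $D\subset\mathbb R^2$, centered at $0$, such that $\Theta$ is the identity outside $\hat D=D\times\mathbb R/\mathbb Z$, and $\Phi(x,t)=(x,t,0)$ outside $D$.

The number $\lambda_0$ is an eigenvalue of a matrix in $SL_2(\mathbb Z)$, so there is an $A$-invariant lattice $\Lambda_0\subset\mathbb R^2$. Take $\Lambda=N\Lambda_0$, with $N$ so large that the compact set
$$\mathcal K=\bigcup_{|j|\leq n}\varphi^j(\hat D)$$
misses all the translates $\hat D+l$, $l\in\Lambda\setminus\{0\}$.

Repeat $\Theta$ and $\Phi$ periodically over the discs $D+l$. This gives a diffeomorphism $\Theta_\Lambda$ of $X$, and a surface $S_\Lambda$, which is the graph of $\sum_l u(\cdot-l)$. Put $g=A\circ\Theta_\Lambda$. Both $g$ and $S_\Lambda$ descend to $P$. We let $G$ be induced by $g^n$, and $S$ by $S_\Lambda$. It remains to check invariance and the estimates.

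Claim: *$g(S_\Lambda)=S_\Lambda$.*

The surface $\Theta(S_0)=A^{-1}(S_0)$ is the graph of $u\circ A$. Hence $\Theta_\Lambda(S_\Lambda)$ is the graph of $\sum_l(u\circ A)(\cdot-l)$. So is $A^{-1}(S_\Lambda)$, because $A\Lambda=\Lambda$. △

Claim: *Each matrix $D^c_pg^n$ is of the form $D^c_{p'}\varphi^n$.*

If the points $p,\dots,g^{n-1}p$ miss all the translates of $\hat D$, the matrix is $\operatorname{diag}(\lambda_0^n,1)$, which is the value of $D^c\varphi^n$ near infinity. Otherwise, after translating $p$ by an element of $\Lambda$, some $g^jp$ with $0\leq j<n$ lies in $\hat D$. The $\varphi$-orbit of that point stays in $\mathcal K$ for $n$ steps in both directions, and $g=\varphi$ near $\mathcal K$. Hence $g^n=\varphi^n$ near $p$. △ □

# 4 Singular classes of smooth diffeomorphisms

We now combine §2 and §3. Theorem A is the case $w=\frac12$ of the following statement. Theorem B follows by taking $w$ small.

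**Theorem 4.1.** Let $w\in(0,\frac12]$ and $\theta>1+2w$. There is a smooth fibered diffeomorphism $f$ of a $5$-torus, with $\dim E^c=2$ and $\max\{\nu,\hat\nu\}^\theta<\gamma\hat\gamma$, having a compact accessibility class which is not the image of a $C^1$ immersion. If $w=\frac12$, then $f$ preserves volume.

*Proof.* Choose $\varepsilon\in(0,w)$ with $1+2w+\varepsilon<\theta$. Take $P,G,S,D,\mu$ from Prop. 3.4.

Let $\chi\geq0$ be a smooth function on $\mathbb R^2/\Lambda$ whose zero set is exactly $D$. Let $\psi^s$ be the flow of $X_H$, where $H=\chi(x,z)\sin(2\pi y)$. This field vanishes over $D$, and equals $2\pi\chi\,\partial_z$ along $\{y=0\}$. Hence $\psi^s$ preserves $S$. The $z$-lines in $\mathbb R^2/\Lambda$ are not closed, so for $s>0$ the map $\psi^s$ moves every point of $S$ which does not lie over $D$.

We make three choices, in this order.

- A number $s_0>0$, so small that the center derivatives of $G\circ\psi^s$ satisfy (3.2) for all $s\in[0,s_0]$.
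- A matrix $B$ as in §2, whose eigenvalue $\lambda$ exceeds $\mu^{-1}$ and the norms of all these center derivatives.
- A smooth function $\beta\colon\mathbb T^2\to[0,s_0]$, with $\beta(b_0)=s_0$ and $\beta=0$ on $\Omega\setminus\{b_0\}$.

On $M=\mathbb T^2\times P$ define
$$f(b,p)=\big(Bb,\ G(\psi^{\beta(b)}(p))\big),\qquad \Sigma=\mathbb T^2\times S.$$
If $w=\frac12$, then $f$ preserves volume.

Let $F^u$ be the unstable eigenline of $B$, and let $F^s$ be spanned by its stable eigenline and by $\partial_x$. By (3.2),
$$\mu\|(D^cf)^{-1}\|<\mu^{w-\varepsilon}<1,\qquad \mu^\theta\,\|D^cf\|\,\|(D^cf)^{-1}\|<1.$$
So $f$ is fibered, with $L=B\oplus\mu$ and $\hat\mu=\lambda^{-1}<\mu$. In Lemma 1.2 take $\nu,\hat\nu$ close to their lower bounds and $\gamma,\hat\gamma$ close to their upper bounds. This gives $\max\{\nu,\hat\nu\}^\theta<\gamma\hat\gamma$.

Claim: *$\Sigma$ is an accessibility class.*

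The set $\Sigma$ is an invariant topological torus of dimension $4=\dim F+1$. By Prop. 3.4 b), each component of $\tilde\Sigma$ has a parametrization by $(b,x,t)$ which preserves $b$ and $x$, and these parametrizations are uniformly Lipschitz. By Cor. 1.4 c), all holonomies preserve $\Sigma$.

Every class in $\Sigma$ contains a point $(0,p)$. The path $s\mapsto h_{s\partial_x}(0,p)$ stays in this class and in the fiber $b=0$. Along its lift the coordinate $x$ is unbounded, so the lift cannot remain over the disjoint discs $D+l$. Hence the class contains a point $(0,p')$ with $p'\in S$ not over $D$. By Lemma 2.2,
$$[\delta,\delta'](0,p')=(0,\psi^{s_0}(p'))\neq(0,p').$$
Prop. 2.1 proves the claim. △

Claim: *$\Sigma$ is not the image of a $C^1$ immersion.*

Otherwise $\Sigma$ is an embedded $C^1$ hypersurface, by Lemma 1.5. Near $\mathbb T^2\times\{o\}$ it is parametrized by $(b,x,t^3,xt)$. Its tangent spaces contain the $b$-directions and the vectors
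$$\partial_x+t\,\partial_y,\qquad 3t^2\,\partial_z+x\,\partial_y .$$
Where $t=0$ and $x\neq0$ they contain $\partial_x$ and $\partial_y$. Where $x=0$ and $t\neq0$ they contain $\partial_z$. By continuity, the tangent space at $(b,o)$ contains all five coordinate directions, a contradiction. △ □

# 5 Loss of regularity under bunching

In this section we prove Theorem C. We start from a smooth map with a flat accessibility class (§5.1) and conjugate it along long orbit segments (§5.2). The conjugation changes the map only at the two ends of each segment, while the class is bent most in the middle (§5.3).

Fix integers $1\leq r\leq q$. Take $B=\begin{pmatrix}5&3\\3&2\end{pmatrix}$, with largest eigenvalue $\lambda$, and put
$$\omega=\frac{9}{10(q+1)},\qquad \kappa=\lambda^\omega .$$

## 5.1 The unperturbed map

Let $P=(\mathbb R/2\pi\mathbb Z)^2$, with coordinates $(z,y)$. For $H_0=\sin z\sin y$, the symmetric part of $DX_{H_0}$ is $\cos z\cos y\cdot\operatorname{diag}(1,-1)$. Modify $H_0$ near the origin to
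$$H=H_0+\rho(z/\varepsilon)\,\rho(y/\varepsilon)\,(zy-H_0).$$
This changes the second derivatives by $O(\varepsilon^2)$. So for small $\varepsilon$ the flow $\varphi^s$ of $X_H$ satisfies $\|D\varphi^s\|\leq e^{1.1|s|}$. It preserves the circle $\{y=0\}$, and $X_H=z\partial_z-y\partial_y$ near the origin.

The automorphism $B$ has five fixed points. Choose two distinct nonzero ones, $b_-$ and $b_+$, and a point $b_*$ with $B^jb_*\to b_\pm$ as $j\to\pm\infty$. The compact sets
$$\Omega_+=\{b_+\}\cup\{B^jb_*:j\geq0\},\qquad \Omega_-=\{b_-\}\cup\{B^jb_*:j<0\}$$
are disjoint from each other and from $\Omega$. Choose smooth functions $\alpha,\beta\colon\mathbb T^2\to[-1,1]$ such that:

- $\alpha=\pm1$ near $\Omega_\pm$, and $\alpha=0$ on $\Omega$;
- $\beta(b_0)=1$, and $\beta=0$ on $\Omega\setminus\{b_0\}$ and near $\Omega_\pm$.

Define a smooth volume-preserving diffeomorphism of $\mathbb T^2\times P$ by
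$$f_0(b,z,y)=\big(Bb,\ \varphi^{\alpha(b)\log\kappa}(z+\beta(b),\,y)\big).$$

**Lemma 5.1.** The map $f_0$, and every $C^1$-close skew product over $B$, is fibered and $q$-bunched. The torus $\Sigma_0=\{y=0\}$ is an accessibility class of $f_0$.

*Proof.* We have $\|(D^cf_0)^{\pm1}\|\leq\kappa^{1.1}$ and $(\kappa^{1.1})^{q+1}=\lambda^{0.99}<\lambda$. So $f_0$ is fibered with $\mu=\hat\mu=\lambda^{-1}$. In Lemma 1.2 we may take constants $\nu=\hat\nu$ and $\gamma=\hat\gamma<1$ with $\nu<\gamma^{q+1}$. The same constants work for nearby skew products.

The holonomies preserve $\Sigma_0$ by Cor. 1.4 c). By Lemma 2.2, $[\delta,\delta']$ acts on the fiber $b=0$ by $z\mapsto z+1$, which has no fixed points. Now apply Prop. 2.1. □

## 5.2 The conjugation

Fix $c\in(0,\frac12)$ so small that:

- $\alpha=\pm1$ and $\beta=0$ on the $c$-neighborhood of $\Omega_\pm$;
- $b_*$ is at distance more than $3c$ from the rest of $\Omega_+\cup\Omega_-$;
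- $X_H$ is linear on $[-2c,2c]^2$.

Let $Q=\{b\in\mathbb R^2:|b|<1\}\times(1,2)\times(-1,1)$. For $m\geq1$ and $|j|\leq m$ define affine embeddings $R_{m,j}\colon Q\to\mathbb T^2\times P$ by
$$R_{m,j}(b,z,y)=\big(B^jb_*+c\lambda^{-m}B^jb,\ \ c\lambda^{-2m}\kappa^{|j|-m}z,\ \ c\lambda^{-2m}\kappa^{m-|j|}y\big).$$
The box $Q_{m,j}=R_{m,j}(Q)$ lies over the $c$-ball around $B^jb_*$, and its fiber coordinates lie in $[-2c,2c]^2$. Therefore
$$f_0\circ R_{m,j}=R_{m,j+1}\qquad(-m\leq j<m).\tag{5.1}$$
Put $\ell_m=c\lambda^{-2m}\kappa^{-m}$. On $Q_{m,0}$ we have $\ell_m<z<2\ell_m$. Note that $\ell_{m+1}<\ell_m/4$.

**Lemma 5.2.** The boxes $Q_{m,j}$ are pairwise disjoint.

*Proof.* Consider two distinct boxes $Q_{m,j}$ and $Q_{m',j'}$. If one of $j,j'$ is negative and the other is not, the boxes lie over sets where $\alpha$ takes different values. Otherwise assume $|j'|\leq|j|$, and apply $f_0^{-j'}$ to reduce to $j'=0$. If then $j\neq0$, the boxes lie over disjoint balls. If $j=0$, their $z$-ranges are disjoint. □

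Choose a field of the form $X_{H'}$, with $H'$ smooth and compactly supported in $Q$, which equals $\partial_y$ near the point $(0,\frac32,0)$. Let $\psi^a$ be its flow, and put
$$a_m=m^{-2}\lambda^{-2m(r-1)},\qquad \psi_{m,j}=R_{m,j}\circ\psi^{a_m}\circ R_{m,j}^{-1}.$$
Extended by the identity, the $\psi_{m,j}$ are smooth diffeomorphisms with disjoint supports. They preserve volume and the coordinate $b$. Define
$$\Psi_N=\prod_{m=m_0}^N\ \prod_{j=-m}^{m-1}\psi_{m,j},\qquad f_N=\Psi_N\circ f_0\circ\Psi_N^{-1}.$$

**Proposition 5.3.** For $m_0$ large, $\Psi_N$ converges uniformly to a homeomorphism $\Psi$, and $f_N$ converges in $C^r$ to a volume-preserving, fibered, $q$-bunched diffeomorphism $f$. The set $\Sigma=\Psi(\Sigma_0)$ is an accessibility class of $f$.

*Proof.* The maps $\psi_{m,j}^{\pm1}$ move points by $O(\lambda^{-2m}\kappa^m)$, which tends to $0$. As their supports are disjoint, both $\Psi_N$ and $\Psi_N^{-1}$ converge uniformly.

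By (5.1) we have $f_0\,\psi_{m,j}\,f_0^{-1}=\psi_{m,j+1}$. Hence the conjugation telescopes:
$$f_N=\Big(\prod_{m=m_0}^N\psi_{m,-m}\,\psi_{m,m}^{-1}\Big)\circ f_0 .$$
The displacement $\psi^{\pm a_m}-\mathrm{id}$ takes values in the fiber directions and has $C^r$ norm $O(a_m)$. The linear part of $R_{m,\pm m}$ multiplies these directions by $c\lambda^{-2m}$, and its inverse has norm $c^{-1}\lambda^{2m}$. So $\psi_{m,-m}$ and $\psi_{m,m}^{-1}$ differ from the identity, in the $C^r$ norm, by
$$O\big(a_m\,\lambda^{-2m}\lambda^{2mr}\big)=O(m^{-2}).$$
Since the supports are disjoint, the displacements add up. Thus $f_N$ converges in $C^r$ to a volume-preserving skew product $f$, and all these maps are at $C^r$-distance $O(1/m_0)$ from $f_0$. For $m_0$ large they are diffeomorphisms to which Lemma 5.1 applies.

By Cor. 1.4 b), $\Psi_N$ intertwines the holonomies of $f_0$ and $f_N$. By Cor. 1.4 a) we may pass to the limit, so $\Psi$ intertwines those of $f_0$ and $f$. Hence $\Psi$ maps accessibility classes onto accessibility classes. □

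## 5.3 The regularity of the class

**Proposition 5.4.** If $\Sigma$ is the image of a $C^s$ immersion with $s\geq1$, then
$$s\leq r-\frac{(r+1)\,\omega}{2+\omega}.$$

*Proof.* The boxes $Q_{m,j}$ with $j\neq0$ stay uniformly away from the fiber over $b_*$. So $\Psi$ is the identity near each point $p_m=(b_*,3\ell_m,0)$, and there $\Sigma$ agrees with $\{y=0\}$. By Lemma 1.5, $\Sigma$ is an embedded $C^s$ hypersurface.

The points $p_m$ converge to $p_\infty=(b_*,0,0)$, so $T_{p_\infty}\Sigma=\ker dy$. Hence near $p_\infty$ the set $\Sigma$ is the graph $y=u(b,z)$ of a $C^s$ function. Since $u(b_*,\cdot)$ vanishes near $3\ell_m$, Taylor's formula at that point gives
$$|u(b_*,\tfrac32\ell_m)|=O(\ell_m^{\,s})=O\big(\lambda^{-(2+\omega)sm}\big).$$

On the other hand, for large $m$ the map $\Psi$ sends $R_{m,0}(0,\frac32,0)\in\Sigma_0$ to $R_{m,0}(0,\frac32,a_m)$. These image points also converge to $p_\infty$. Therefore
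$$u(b_*,\tfrac32\ell_m)=c\lambda^{-2m}\kappa^ma_m=c\,m^{-2}\lambda^{-(2r-\omega)m}.$$
Letting $m\to\infty$ we get $(2+\omega)s\leq2r-\omega$, which is the stated bound. □

*Proof of Theorem C.* Take $f$ and $\Sigma$ from Prop. 5.3. The bound in Prop. 5.4 is smaller than $r$. If $q=r$, then $(r+1)\omega=0.9$ and $\omega\leq0.45$, so the bound is smaller than $r-\frac13$. □

# A On the model vector field

In this appendix we prove Prop. 3.2, with the notation of §3.1. We write down a field which has the desired form near $o$ and along $\{x=0\}$. We then make it tangent to $S_0$ using the following lemma.

**Lemma A.1.** Let $u_0\in C_c^\infty(\mathbb R^2)$ vanish near the origin and on $\{x=0\}$. Then $u_0=U\circ\Phi$ for some $U\in C^\infty_c(X)$ which vanishes near $o$ and on $\{x=0\}$.

*Proof.* Write $u_0=xu_1$, with $u_1$ smooth and compactly supported away from the origin. By Lemma 3.1, $u_1\circ\Phi^{-1}$ extends to some $U_1\in C_c^\infty(X\setminus\{o\})$. Take $U=xU_1$. □

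Fix a smooth function $k\colon\mathbb R/\mathbb Z\to\mathbb R$ with $k(y)=(1-w)y$ near $0$ and $|k'|\leq1-w$.

## A.1 The case $w<\frac12$

Put $e(z)=1+(3w-1)\rho(z)$, which is positive, and
$$V_1=V_0+\rho(x)\rho(z)\big((3w-1)z\,\partial_z-k(y)\,\partial_y\big).$$
Near $o$ this equals $-x\partial_x+3wz\,\partial_z+(w-1)y\,\partial_y$.

The function $v_0=\zeta\cdot(e\circ\zeta)/\zeta'$ equals $wt$ near $0$ and $t$ for $|t|\geq2$. In particular it is smooth. On $\mathbb R^2$ define
$$v=-x\,\partial_x+\big((1-\rho(x))\,t+\rho(x)\,v_0(t)\big)\partial_t .$$
The difference $D\Phi(v)-V_1\circ\Phi$ has compact support and no $x$-component. It vanishes near the origin, because there $v(t^3)=3wt^3$ and $v(xt)=(w-1)xt$. It vanishes on $\{x=0\}$, because there $\Phi=(0,\zeta,0)$ and both terms equal $\zeta\,e(\zeta)\,\partial_z$.

Extend its $z$- and $y$-components by Lemma A.1, and add the resulting field to $V_1$. We obtain $V$ with $V\circ\Phi=D\Phi(v)$. Both $V$ and $v$ are complete, so the flow of $V$ preserves $S_0$. Since $V=V_1$ on $\{x=0\}$, items a), b) and c) hold.

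The zeros of $V$ are the points $(0,0,y)$ with $k(y)=0$. The eigenvalues there are $3w$ and $-k'(y)\in[w-1,1-w]$. This gives d). □

## A.2 The case $w=\frac12$

We look for $V$ of the form $V_0+X_H$, with $H\in C_c^\infty(X)$. Such a field satisfies a) and e). We have
$$\iota_V(dx\wedge dz\wedge dy)=-d(xz)\wedge dy-dx\wedge dH .$$
The field $V$ is tangent to $S_0\setminus\{o\}$ if $\Phi$ pulls this form back to zero. That is the case when $H\circ\Phi$ equals
$$I(x,t)=\int_0^t\big(xZ_tY_x-(xZ)_xY_t\big)(x,t')\,dt'.$$

Claim: *$I$ has compact support.*

For $|x|>2$ we have $Y=0$, so $I=0$. For large positive $t$, integrate by parts, using that $Y$ vanishes at both ends:
$$I(x,t)=\partial_x\Big(x\int_0^\infty Z_t\,Y\,dt'\Big).$$
This is zero by (3.1), since $Z_t=1-\rho(x)+\rho(x)\zeta'$. The same holds for large negative $t$, because $Z_tY$ is odd in $t$. △

Put $H_1=\rho(x)\rho(z)\,z\,k(y)$. Both $I$ and $H_1\circ\Phi$ have compact support and vanish on $\{x=0\}$. Both equal $\frac12xt^4$ near the origin. Apply Lemma A.1 to $I-H_1\circ\Phi$ to obtain $U$, and set $H=H_1+U$.

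Then $H\circ\Phi=I$. On $\{x=0\}$ the field $X_U$ vanishes, so there
$$V=z\big(1+\rho(z)k'(y)\big)\,\partial_z-(z\rho(z))'\,k(y)\,\partial_y .$$
Hence $V(o)=0$. As $V$ is tangent to the closed submanifold $S_0\setminus\{o\}$ of $X\setminus\{o\}$, its flow preserves $S_0$. This is b). Item c) holds because $|k'|\leq\frac12$.

The zeros of $V$ are again the points $(0,0,y)$ with $k(y)=0$, and the eigenvalues there are $1+k'(y)$ and $-k'(y)$. They are at least $-\frac12$ and differ by at most $2$, which is d). □
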